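\documentclass[a4paper,11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\VC}{\mathcal{VC}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
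\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{Generalized crossed products of II$_1$ factors with free-by-cyclic groups, and Popa's vanishing cohomology problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a finitely generated virtually free-by-cyclic group with no subgroup $\FF_k\rtimes\ZZ$, $2\le k<\infty$. We prove that the $2$-cocycle of every free cocycle action of $\Gamma$ on a II$_1$ factor is a coboundary. This settles Popa's vanishing cohomology problem for all finitely generated one-relator groups with torsion or with negative immersions, all finitely generated Kleinian groups of infinite covolume, and all cubulated hyperbolic groups of conformal dimension less than two. The von Neumann algebras of these groups therefore embed in $L(\FF_2)$. The main step is an extension theorem: if $H$ is a finitely generated subgroup of a free group $F$ of finite rank, and every larger subgroup has larger rank, then each splitting of a free generalized crossed product over $H$ extends to $F$.
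\end{abstract}

\section*{Introduction}

A free cocycle action of a countable group $\Gamma$ on a II$_1$ factor $N$ consists of automorphisms $\sigma_g$ of $N$, outer for $g\ne1$, and unitaries $v_{g,h}\in N$ such that
\[
\sigma_g\sigma_h=\mathrm{Ad}(v_{g,h})\,\sigma_{gh},\qquad v_{g,h}v_{gh,k}=\sigma_g(v_{h,k})v_{g,hk}.
\]
Jones \cite{Jones} and Sutherland \cite{Suth} showed that $v$ is a coboundary when $\Gamma$ is finite. Ocneanu \cite{Ocn} did so when $\Gamma$ is amenable and $N$ is hyperfinite. Popa \cite{Popa} posed the problem of identifying the class $\VC$ of those groups for which $v$ is a coboundary for every $N$ and every free cocycle action. He proved that $\VC$ contains the amenable groups and is closed under free products amalgamated over finite groups, and he noted that no other examples were known. He also stressed that any ``exotic'' member of $\VC$ would give an embedding $L(\Gamma)\subseteq L(\FF_2)$, through a construction of Connes and Jones \cite{CJ}.

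The same data have a long history in ring theory. Following Kanzaki \cite{Kan} and Miyashita \cite{Miy}, El Kaoutit and G\'omez-Torrecillas \cite{EG} study a homomorphism from a group to the Picard group of a ring by assembling the invertible bimodules into one graded ring, a generalized crossed product. A $3$-cocycle obstructs the existence of this ring. Once it exists, questions about cocycles become computations with homogeneous elements. The situation is similar for $\Gamma\to\Out(N)\subseteq\Pic(N)$, where the $3$-cocycle is that of Nakamura and Takeda \cite{NT}. Popa's problem then asks for homogeneous unitaries which satisfy the relations of $\Gamma$. Averaging over the unitary group of $N$ kills every component of nontrivial degree, and we use this to reduce the equations to a question about scalar functions on a free group.

The result of this paper is that \emph{a finitely generated virtually free-by-cyclic group belongs to $\VC$ whenever it has no subgroup $\FF_k\rtimes\ZZ$ with $2\le k<\infty$}. This covers the finitely generated one-relator groups with torsion, generic one-relator groups on at least three generators, the finitely generated Kleinian groups of infinite covolume, and the cubulated hyperbolic groups of conformal dimension less than two. Among them are hyperbolic groups whose boundary is a Sierpi\'nski carpet or a Menger curve. These do not split over any amenable subgroup, even virtually, and we reach them by proving that $\VC$ is closed under a large class of amalgams over non-amenable subgroups. We do not determine the whole of $\VC$; see Subsection \ref{ss:comp}.

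Section \ref{sec:1} sets up generalized crossed products of II$_1$ factors. In Section \ref{sec:2} we construct functions of finite energy adapted to a strictly compressed subgroup of a free group (Proposition \ref{prop:dir}). Section \ref{sec:3} turns these functions into a random walk on homogeneous unitaries, which proves the extension theorem (Theorem \ref{thm:ext}). In Section \ref{sec:4} we show that our groups are virtually amalgams of the required kind, and we deduce the main result (Theorem \ref{thm:main}).

\medskip
\noindent\textbf{Notations and basic notions:}
\smallskip

Groups are countable. We write $\FF_k$ for the free group of rank $k$, and $\rk$ for the rank of a free group or of a quadratic form. A group is \emph{free-by-cyclic} if it has the form $K\rtimes\ZZ$ with $K$ free, of finite or infinite rank.

The letter $N$ denotes a II$_1$ factor with trace $\tau$, and $\|x\|_p=\tau(|x|^p)^{1/p}$. We write $[x,y]=xy-yx$, and $\ii$ for the imaginary unit. Every random variable takes finitely many values, so the expectation $\EE$ is a finite convex combination.

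\section{Generalized crossed products of II$_1$ factors.}\label{sec:1}

We first restate the problem in terms of graded rings. We then give three lemmas, whose proofs use standard techniques.

\begin{definition}
A \emph{generalized crossed product} of $N$ with $\Gamma$ is a graded $*$-algebra $\Delta=\bigoplus_{g\in\Gamma}\Delta_g$ such that $\Delta_1=N$, $\Delta_g^*=\Delta_{g^{-1}}$, and each $\Delta_g$ contains a unitary. It is \emph{free} if, for $g\neq1$, no nonzero element of $\Delta_g$ commutes with $N$. A \emph{splitting} of $\Delta$ over a subgroup $H$ is a family of unitaries $U_h\in\Delta_h$, $h\in H$, with $U_hU_{h'}=U_{hh'}$.
\end{definition}

Each $\Delta_g$ is an invertible $N$-bimodule, and the multiplication is a factor map in the sense of \cite[Section 2]{EG}. A choice of unitaries $u_g\in\Delta_g$ gives a cocycle action $\sigma_g=\mathrm{Ad}(u_g)$, $v_{g,h}=u_gu_hu_{gh}^*$, and every cocycle action arises in this way. The two notions of freeness agree, and $v$ is a coboundary exactly when $\Delta$ splits over $\Gamma$; see \cite[1.1, 1.4]{Popa}. Thus $\Gamma\in\VC$ means that every free generalized crossed product with $\Gamma$ splits over $\Gamma$.

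We extend $\tau$ by zero on the $\Delta_g$, $g\ne1$, and put $\|x\|_2=\tau(x^*x)^{1/2}$. The unit ball of $\Delta_g$ and the set of its unitaries are complete for this norm, since this holds in $N$.

\begin{theorem}[{\cite[Theorem 0.1]{Popa}}]\label{thm:popa}
Every free product of amenable groups belongs to $\VC$.
\end{theorem}

\begin{lemma}\label{lem:index}
If $\Gamma$ has a subgroup of finite index $\Gamma_0\in\VC$, then $\Gamma\in\VC$.
\end{lemma}
\begin{proof}
Let $\Delta$ be a free generalized crossed product with $\Gamma$. Choose matrix units $e_{xy}\in N$, indexed by $\Gamma/\Gamma_0$, with $\sum_xe_{xx}=1$. Put $p=e_{oo}$, where $o$ is the trivial coset. Projections of equal trace are equivalent in $N$. So for all $g$ and $x$ there is $v\in\Delta_g$ with $v^*v=p$ and $vv^*=e_{xx}$.

In particular $\bigoplus_{h\in\Gamma_0}p\Delta_hp$ is a generalized crossed product of $pNp$. It is free: if $y\in p\Delta_hp$ commutes with $pNp$, then $\sum_xe_{xo}ye_{ox}$ commutes with $N$. Let $U$ be a splitting of it. Take coset representatives $g_x$, and $v_x\in\Delta_{g_x}$ with $v_x^*v_x=p$ and $v_xv_x^*=e_{xx}$. Then
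\[
g\longmapsto\sum_x v_{gx}\,U_{g_{gx}^{-1}gg_x}\,v_x^*
\]
is a splitting of $\Delta$ over $\Gamma$.
\end{proof}

\begin{lemma}\label{lem:av}
Let $\Delta$ be free, let $x_1,\dots,x_n$ be homogeneous elements, and let $\varepsilon>0$. There is a random unitary $v\in N$, having the same law as $\ii v$, such that
\[
\|\EE(vx_kv^*)-\tau(x_k)\|_2<\varepsilon,\qquad \|\EE(v^*x_kv)-\tau(x_k)\|_2<\varepsilon\qquad(1\le k\le n).
\]
\end{lemma}
\begin{proof}
The $\|\cdot\|_2$-closed convex hull of the tuples $(ux_ku^*)_k$, with $u\in N$ unitary, consists of tuples of homogeneous elements. Its unique element of least norm commutes with $N$, so it equals $(\tau(x_k))_k$. Hence some random unitary $v_1$ satisfies the first inequalities. Let $v_2$ be an independent copy of $v_1$, and let $\zeta$ be an independent uniform fourth root of unity. Then $v=\zeta v_2^*v_1$ has the stated properties.
\end{proof}

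\begin{lemma}\label{lem:log}
Every unitary $W\in N$ can be written as $e^{\ii b}$, with $b=b^*\in N$, $\tau(b)=0$ and $\|b\|_1\le\pi\|W-1\|_2$.
\end{lemma}
\begin{proof}
Write $W=e^{\ii b_0}$ with $-\pi\le b_0\le\pi$, so that $|b_0|\le\frac\pi2|W-1|$. A maximal abelian subalgebra containing $b_0$ is diffuse. It therefore contains a projection $p$ of trace $|\tau(b_0)|/2\pi$. Take $b=b_0\mp2\pi p$, with the sign which gives $\tau(b)=0$. Then $\|b\|_1\le2\|b_0\|_1\le\pi\|W-1\|_2$.
\end{proof}

\section{Strictly compressed subgroups and Dirichlet functions.}\label{sec:2}

Let $F$ be a free group with a finite basis $S$, and put $S^\pm=S\cup S^{-1}$. A function $u$ on $F$ is \emph{Dirichlet} if $\sum_{g\in F,\,s\in S}|u(gs)-u(g)|^2<\infty$.

\begin{definition}
A finitely generated subgroup $H\le F$ is \emph{strictly compressed} if $\rk L>\rk H$ for every subgroup $L$ with $H\subsetneq L\subseteq F$.
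\end{definition}

We fix such a subgroup $H$, and look for Dirichlet functions with prescribed increments along a basis of $H$. The method is a renormalization of finite electrical networks, like the one used for finitely ramified fractals; compare \cite{Sabot}.

A \emph{network} on a finite set $V$ is a quadratic form $D(f)=\sum_{\{x,y\}}c_{xy}(f(x)-f(y))^2$ on $\RR^V$, the sum being over pairs of distinct points, with conductances $c_{xy}\ge0$. Its \emph{components} are those of the graph of positive conductances. Thus $\rk D$ is $|V|$ minus the number of components.

For $\emptyset\ne V'\subseteq V$, let $(D|V')(f)$ be the minimum of $D$ over the extensions of $f\in\RR^{V'}$. Eliminating one point $z$ replaces $c_{xy}$ by $c_{xy}+c_{xz}c_{zy}/\sum_{x'}c_{zx'}$, where $0/0=0$. So $D|V'$ is a network, it depends continuously on $D$, and its components are the nonempty intersections of $V'$ with those of $D$.

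For positive semidefinite forms $D,E$ with $\ker E\subseteq\ker D$, put $\tr(D:E)=\sum_kD(f_k)$, where the $f_k$ form an $E$-orthonormal basis modulo $\ker E$. This number is additive in $D$, and $\tr(E:E)=\rk E$. It does not increase when $E$ is replaced by a larger form with the same kernel. If $D(f)$ depends only on the restriction of $f$ to $V'$, then
\begin{equation}\label{eq:tr}
\tr(D:E)=\tr(D:E|V').
\end{equation}
To see this, choose a basis made of functions vanishing on $V'$ and of minimizing extensions.

Now take a finite connected subgraph $Y$ of the Schreier graph of $H\backslash F$ which contains the vertex $o=H$ and all the edges at $o$, and which has $\pi_1(Y,o)=H$. Let $V$ be its vertex set. For $s\in S^\pm$, let $V_s$ be the set of vertices whose outgoing edge labelled $s$ lies in $Y$. Then $o\in V_s$, and $v\mapsto vs$ is a bijection $V_s\to V_{s^{-1}}$.

Let $D_0$ be the network on $V$ with all conductances $1$. Consider tuples $\bD=(D_s)_{s\in S^\pm}$, where $D_s$ is a network on $V_s$; we also evaluate $D_s$ on $\RR^V$, by restriction. For $\varepsilon\ge0$ we define another such tuple by
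\begin{equation}\label{eq:Lambda}
(\Lambda_\varepsilon\bD)_s(f)=\min\Big\{\varepsilon D_0(f')+\sum_{s'\ne s^{-1}}D_{s'}(f')\ :\ f'\in\RR^V,\ f'(vs)=f(v)\text{ for }v\in V_s\Big\}.
\end{equation}

\begin{lemma}\label{lem:super}
There is a tuple $\bD$ such that $(\Lambda_1\bD)_s\le D_s$ for all $s\in S^\pm$.
\end{lemma}
\begin{proof}
If every $V_s$ is a point, take $\bD=0$. Otherwise the tuples of total conductance $1$ form a nonempty simplex, and $\Lambda_\varepsilon$ does not vanish on it when $\varepsilon>0$. By Brouwer's theorem the simplex contains a tuple $\bD^\varepsilon$ with $\Lambda_\varepsilon\bD^\varepsilon=\rho_\varepsilon\bD^\varepsilon$ for some $\rho_\varepsilon>0$. If $\rho_\varepsilon\le1$ for some $\varepsilon$, then $\bD^\varepsilon/\varepsilon$ is as required.

Suppose that this never happens. Letting $\varepsilon\to0$ along a subsequence, we obtain $\bD\ne0$ and $\rho\ge1$ with $\Lambda_0\bD=\rho\bD$. Let $D'_s$ be the network $D_{s^{-1}}$, transported to $V_s$. The network $E=\sum_{s\in S^\pm}D_s$ on $V$ then satisfies
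\[
E|V_s=D_s+\rho D'_s .
\]
Write $v\sim v'$ when $v$ and $v'$ lie in one component of $E$. On $V_s$ the classes of $\sim$ are the components of $D_s+D'_s$. Hence, for $v,v'\in V_s$, we have $v\sim v'$ if and only if $vs\sim v's$. There is therefore a quotient graph $\overline Y$ of $Y$, with vertex set $V/{\sim}$, whose edges labelled $s\in S$ are the elements of $V_s/{\sim}$.

We now count as in Foster's theorem on effective resistances. By \eqref{eq:tr} and $\rho\ge1$,
\[
\rk E=\sum_{s\in S^\pm}\tr(D_s:D_s+\rho D'_s)\le\sum_{s\in S^\pm}\tr(D_s:D_s+D'_s)=\sum_{s\in S}\rk(D_s+D'_s),
\]
where the last step pairs $s$ with $s^{-1}$. The left side is the number of vertices lost in passing from $Y$ to $\overline Y$, and the right side is the number of edges lost. So $\chi(\overline Y)\ge\chi(Y)$.

The subgroup $L\supseteq H$ read on the loops of $\overline Y$ at the base point thus has $\rk L\le\rk H$. As $E\ne0$, there are paths in $Y$ from $o$, with labels $x$ and $y$, such that $Hx\ne Hy$ and $Hx\sim Hy$. Then $xy^{-1}\in L\setminus H$, which contradicts strict compression.
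\end{proof}

\begin{proposition}\label{prop:dir}
There are a basis $h_1,\dots,h_r$ of $H$ and real Dirichlet functions $u_1,\dots,u_r$ on $F$ such that
\[
u_m(gh_j)-u_m(g)=\begin{cases}1&\text{if }(g,j)=(1,m),\\0&\text{otherwise.}\end{cases}
\]
\end{proposition}
\begin{proof}
Choose a spanning tree of $Y$. List the remaining edges as $(v_j,s_j)$, with $s_j\in S$ and $v_j\in V_{s_j}$, and let $h_j$ be the corresponding basis of $H$. Fix $m$, and take $\bD$ from Lemma \ref{lem:super}.

We define $f_g\in\RR^V$ for every reduced word $g$. If $g$ does not begin with $s_m$, put $f_g=0$. Let $f_{s_m}$ realize the minimum $(\Lambda_1\bD)_{s_m}(\mathbf 1_{v_m})$ in \eqref{eq:Lambda}. If $g$ begins with $s_m$ and $gs$ is reduced, let $f_{gs}$ realize the minimum $(\Lambda_1\bD)_s(f_g|_{V_s})$. In the last case
\[
D_0(f_{gs})+\sum_{s'\ne s^{-1}}D_{s'}(f_{gs})\le D_s(f_g).
\]
These inequalities telescope, and give $\sum_gD_0(f_g)\le D_{s_m}(\mathbf 1_{v_m})<\infty$. Moreover, for $g\in F$, $s\in S$ and $v\in V_s$,
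\begin{equation}\label{eq:jump}
f_{gs}(vs)-f_g(v)=\begin{cases}1&\text{if }(g,v,s)=(1,v_m,s_m),\\0&\text{otherwise.}\end{cases}
\end{equation}

Put $u(g)=f_g(o)$. With at most one exception,
\[
|u(gs)-u(g)|^2=|f_{gs}(o)-f_{gs}(os)|^2\le D_0(f_{gs}),
\]
so $u$ is Dirichlet. Let $p$ label the path from $o$ to $v_m$ in the spanning tree. Adding \eqref{eq:jump} along the loop $h_j$, we find that $u(gh_j)-u(g)$ is $1$ if $j=m$ and $gp=1$, and is $0$ otherwise. Take $u_m(g)=u(p^{-1}g)$.
\end{proof}

\begin{remark}
Jaikin-Zapirain \cite{JZ} proved that a subgroup with no overgroup of smaller rank is $L^2$-independent. This gives increments as above up to an arbitrarily small error in $\ell^2$. We need them exactly, and this is where strictness is used.
\end{remark}

\section{An extension theorem for splittings.}\label{sec:3}

We keep $F$, $H$, the $h_j$ and the $u_m$, and we fix a free generalized crossed product $\Delta$ of $N$ with $F$. A splitting $U$ over $F$ is just a choice of unitaries $U_s\in\Delta_s$, $s\in S$. We want to move these so that the $U_{h_j}$ reach prescribed values. We shall use random perturbations whose first order effect on $U_{h_j}$ is negligible, and whose second order effect is prescribed. As with L\'evy's stochastic area, the second order effect is the area of a plane polygon.

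Consider functions $w$ on the oriented edges $(g,s)\in F\times S^\pm$ of the Cayley tree, with $w(gs,s^{-1})=-w(g,s)$. If $e_1,\dots,e_\ell$ is the geodesic path from $g$ to $gh_j$, put
\[
dw(g,j)=\sum_kw(e_k),\qquad A(w)(g,j)=\sum_{k<l}\Imag\big(\overline{w(e_k)}\,w(e_l)\big).
\]
These paths have bounded length, and each edge lies on boundedly many of them. So $d$ is bounded on $\ell^1$ and on $\ell^2$, and $A:\ell^2\to\ell^1$ is continuous.

\begin{lemma}\label{lem:area}
For each $m$ there are a complex $w_m\in\ell^2$ and a real $y_m\in\ell^1$ such that $dw_m=0$ and $A(w_m)+dy_m=\mathbf 1_{(1,m)}$.
\end{lemma}
\begin{proof}
Put $\varphi=e^{2\pi\ii u_m}$ and $\theta(g,s)=2\pi(u_m(gs)-u_m(g))$, and define
\[
w_m(g,s)=\frac{\varphi(gs)-\varphi(g)}{\sqrt{2\pi}},\qquad y_m=\frac{\theta-\sin\theta}{2\pi}.
\]
Since $\theta\in\ell^2$, we have $w_m\in\ell^2$ and $y_m\in\ell^1$. Let $\varphi_0,\dots,\varphi_\ell$ be the values of $\varphi$ along the path from $g$ to $gh_j$. Proposition \ref{prop:dir} gives $\varphi_\ell=\varphi_0$. Hence $dw_m=0$, and
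\[
2\pi A(w_m)(g,j)=\sum_l\Imag\big((\overline{\varphi_{l-1}}-\overline{\varphi_0})(\varphi_l-\varphi_{l-1})\big)=\sum_l\sin\theta(e_l).
\]
Therefore $A(w_m)+dy_m=d\theta/2\pi=\mathbf 1_{(1,m)}$.
\end{proof}

Let $U$ be a splitting over $F$, and let $X=(X_s)_{s\in S}$ be a tuple of skew-adjoint elements of $N$. Write $h_j=s_1\cdots s_\ell$ as a reduced word, with prefixes $p_k=s_1\cdots s_k$. Put
\[
X_{j,k}=\begin{cases}U_{p_{k-1}}X_{s_k}U_{p_{k-1}}^*&\text{if }s_k\in S,\\[2pt] -U_{p_k}X_{s_k^{-1}}U_{p_k}^*&\text{if }s_k\in S^{-1}.\end{cases}
\]
The splitting defined by $U'_s=\exp(X_s)U_s$ satisfies
\begin{equation}\label{eq:prod}
U'_{h_j}=\exp(X_{j,1})\cdots\exp(X_{j,\ell})\,U_{h_j}.
\end{equation}
Up to terms of order three, the product of exponentials is $1+\partial_jX+\frac12(\partial_jX)^2+Q_j(X)$, where
\[
\partial_jX=\sum_kX_{j,k},\qquad Q_j(X)=\frac12\sum_{k<l}[X_{j,k},X_{j,l}].
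\]

\begin{lemma}\label{lem:step}
There is a constant $C>0$, depending only on the $w_m$ and $y_m$, with the following property. Let $b_1,\dots,b_r\in N$ be self-adjoint of trace zero, put $\beta=\sum_j\|b_j\|_1$, and let $\eta>0$. Then there is $M<\infty$ such that, for every splitting $U$ over $F$, there are a random tuple $X$ of mean zero and a non-random tuple $X'$, with skew-adjoint entries of operator norm at most $M$, which satisfy
\begin{align}
\sum_s\big(\EE\|X_s\|_2^2+2\|X'_s\|_1\big)&\le C\beta+\eta,\label{eq:cost}\\
\sum_j\big(\EE\|\partial_jX\|_2^2+2\|\EE Q_j(X)+\partial_jX'-\ii b_j\|_1\big)&\le\eta.\label{eq:drift}
\end{align}
\end{lemma}
\begin{proof}
We have $b_j=(b_j^+-\tau(b_j^+))-(b_j^--\tau(b_j^-))$, where $b_j^\pm$ are the positive and negative parts, and $\beta=\sum_j\tau(b_j^++b_j^-)$. The expectations in \eqref{eq:cost} and \eqref{eq:drift} are additive over independent tuples of mean zero. So, after adding $2r$ independent contributions, it suffices to treat the following case. One element $b_m$ equals $b=\pm(a-\tau(a))$ with $a\ge0$, the other $b_j$ vanish, and $\beta$ is replaced by $\tau(a)$.

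Let $w$ and $y$ be the truncations of $w_m$ and $y_m$ to a finite symmetric set of edges. By Lemma \ref{lem:area} we can choose this set, independently of $U$, so that
\begin{equation}\label{eq:trunc}
2\tau(a)\|dw\|_2^2+4\tau(a)\|A(w)+dy-\mathbf 1_{(1,m)}\|_1<\eta.
\end{equation}
Let $v$ be a random unitary as in Lemma \ref{lem:av}. Put $Z=a^{1/2}v$ if the sign is $+$, and $Z=va^{1/2}$ if it is $-$. For $x\in N$ write $x^g=U_g^*xU_g$. For a finitely supported $c:F\to\CC$ write
\[
\xi(c)=\sum_g\big(c(g)Z^g-\overline{c(g)}\,(Z^g)^*\big).
\]
We take
\[
X_s=\xi\big(w(\cdot,s)\big),\qquad X'_s=\ii\sum_gy(g,s)\,b^g.
\]
Then $\EE X=0$, and the operator norms are bounded independently of $U$ and $v$. Since $U_px^gU_p^*=x^{gp^{-1}}$, we have $X_{j,k}=\xi(c_{j,k})$, where $c_{j,k}(g)$ is the value of $w$ on the $k$-th edge of the path from $g$ to $gh_j$. In the same way $\partial_jX'=\ii\sum_gdy(g,j)b^g$.

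Write $\approx$ for an equality up to an error in $\|\cdot\|_2$ which the choice of $v$ makes arbitrarily small. Only finitely many pairs $g,g'\in F$ are involved. As $v$ and $\ii v$ have the same law, $\EE(Z^gZ^{g'})=0$. For $g\neq g'$, the elements $U_gU_{g'}^*$ and $a^{1/2}U_gU_{g'}^*a^{1/2}$ are homogeneous of nontrivial degree. Applying Lemma \ref{lem:av} to them and to $a$, we get
\[
\EE\big(Z^g(Z^{g'})^*\big)\approx0,\qquad\EE\big((Z^g)^*Z^{g'}\big)\approx0\qquad(g\ne g'),\qquad\EE[Z,Z^*]\approx b.
\]
Also $\|Z\|_2^2=\tau(a)$. For the finitely many functions $c,c'$ which occur, it follows that
\[
\EE\|\xi(c)\|_2^2\approx2\tau(a)\|c\|_2^2,\qquad \tfrac12\EE[\xi(c),\xi(c')]\approx\ii\sum_g\Imag\big(\overline{c(g)}c'(g)\big)\,b^g.
\]
Since $\|b\|_1\le2\tau(a)$, this gives \eqref{eq:cost} for any $C\ge\max_m(2\|w_m\|_2^2+4\|y_m\|_1)$. It also gives
\[
\sum_j\EE\|\partial_jX\|_2^2\approx2\tau(a)\|dw\|_2^2,\qquad\EE Q_j(X)+\partial_jX'\approx\ii\sum_g\big(A(w)+dy\big)(g,j)\,b^g,
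\]
and so \eqref{eq:drift} follows from \eqref{eq:trunc}.
\end{proof}

\begin{proposition}\label{prop:walk}
Let $U$ be a splitting over $F$, let the $b_j$ and $\beta$ be as in Lemma \ref{lem:step}, and let $\delta>0$. There is a splitting $U'$ over $F$ such that
\[
\sum_j\|U'_{h_j}-e^{\ii b_j}U_{h_j}\|_2^2\le\delta,\qquad\sum_s\|U'_s-U_s\|_2^2\le2C\beta.
\]
\end{proposition}
\begin{proof}
We may assume $\beta>0$. Put $\lambda=\delta/(2C\beta)$. For a splitting $V$ and $t\in[0,1]$, let
\[
\Psi_t(V)=\sum_j\|V_{h_j}-e^{\ii tb_j}U_{h_j}\|_2^2+\lambda\sum_s\|V_s-U_s\|_2^2.
\]
It suffices to find $U'$ with $\Psi_1(U')\le\delta$. Fix $\eta>0$ with $(1+\lambda)\eta\le\delta/4$, and let $\kappa=1/n$.

Given a splitting $V$, take the tuples $X,X'$ that Lemma \ref{lem:step} provides for $V$. Put $V'_s=\exp(\sqrt\kappa X_s+\kappa X'_s)V_s$. By \eqref{eq:prod} and $\EE X=0$,
\begin{align*}
\EE V'_s&=\big(1+\kappa(X'_s+\tfrac12\EE X_s^2)\big)V_s+O(\kappa^{3/2}),\\
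e^{-\ii\kappa b_j}\,\EE V'_{h_j}&=\big(1+\kappa(\EE Q_j(X)+\partial_jX'-\ii b_j+\tfrac12\EE(\partial_jX)^2)\big)V_{h_j}+O(\kappa^{3/2}).
\end{align*}
The errors are in operator norm. They are uniform in $V$, because $M$ does not depend on $V$.

For unitaries $W,W'$ of the same degree, $\|W-W'\|_2^2=2-2\operatorname{Re}\tau(WW'^*)$ is an affine function of $W$. So \eqref{eq:cost} and \eqref{eq:drift} give
\[
\EE\Psi_{t+\kappa}(V')\le\Psi_t(V)+\kappa\big(\eta+\lambda(C\beta+\eta)\big)+O(\kappa^{3/2})\le\Psi_t(V)+\tfrac34\kappa\delta+O(\kappa^{3/2}).
\]
Some value of $V'$ satisfies the same bound. Start from $\Psi_0(U)=0$ and make $n$ such steps. We reach a splitting $U'$ with $\Psi_1(U')\le\frac34\delta+O(n^{-1/2})$, which is at most $\delta$ for large $n$.
\end{proof}

\begin{theorem}\label{thm:ext}
Let $H$ be a strictly compressed subgroup of a free group $F$ of finite rank, and let $\Delta$ be a free generalized crossed product of a II$_1$ factor with $F$. Every splitting of $\Delta$ over $H$ extends to a splitting over $F$.
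\end{theorem}
\begin{proof}
Let $W$ be a splitting over $H$, and let $U^0$ be any splitting over $F$. Given $U^n$, the unitaries $W_{h_j}(U^n_{h_j})^*$ lie in $N$. Write them as $e^{\ii b_j}$, by Lemma \ref{lem:log}. Let $U^{n+1}$ be given by Proposition \ref{prop:walk} with $\delta=16^{-n-1}$.

For $n\ge1$ we have $\sum_j\|U^n_{h_j}-W_{h_j}\|_2^2\le16^{-n}$, so the next step has $\beta\le\pi\sqrt r\,4^{-n}$. Hence $\|U^{n+1}_s-U^n_s\|_2=O(2^{-n})$, and $U^n_s$ converges to a unitary $U_s\in\Delta_s$. Products and adjoints of unitaries are continuous for $\|\cdot\|_2$. So the resulting splitting has $U_{h_j}=W_{h_j}$ for all $j$.
\end{proof}

\begin{corollary}\label{cor:amalgam}
Let $H$ be a strictly compressed subgroup of a free group $F$ of finite rank. If $H$ is also embedded in a group $P\in\VC$, in any way, then $F*_HP\in\VC$.
\end{corollary}
\begin{proof}
A free generalized crossed product with $F*_HP$ splits over $P$. Restrict the splitting to $H$ and extend it to $F$. The two splittings agree on $H$, so they define one over the amalgam.
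\end{proof}

\section{The vanishing theorem for free-by-cyclic groups.}\label{sec:4}

In the first two subsections, $G=K\rtimes\langle t\rangle$ is finitely generated, $K$ is free, and $G$ has no subgroup $\FF_k\rtimes\ZZ$ with $2\le k<\infty$. We write $\psi(x)=txt^{-1}$, and $G_n=\langle K,t^n\rangle$. We shall show that some $G_n$ is an amalgam as in Corollary \ref{cor:amalgam}.

We recall some consequences of the Kurosh subgroup theorem. A \emph{free factor system} of a free group is a finite set of conjugacy classes of nontrivial finitely generated subgroups, with representatives $M_1,\dots,M_p$ such that $M_1*\dots*M_p$ is a free factor. Write $\cA\preceq\cB$ if each member of $\cA$ is conjugate into a member of $\cB$. In that case the members of $\cA$ which lie in a given member of $\cB$ form a free factor system of it. Consequently the \emph{complexity} $\sum_i(2\rk M_i-1)$ is strictly increasing for $\preceq$.

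If $H\le K$ is finitely generated and $L$ is a free factor of $K$, the nontrivial intersections of $H$ with conjugates of $L$ form a free factor system $H\wedge L$ of $H$. The same holds with a free factor system of $K$ in place of $L$.

\subsection{Two chains of free factors.}

The structure described here is close to that in \cite{Linton}; we prove the form we need.

\begin{lemma}\label{lem:line}
There are decompositions $K=P_j*E_j*Q_j$, $j\in\ZZ$, each carried to the next by $\psi$, with $E_j$ finitely generated, such that:
\begin{enumerate}
\item the groups $L_j=P_j*E_j$ increase with $j$, and the groups $R_j=E_j*Q_j$ decrease;
\item for $n\ge1$, the group $K_n=R_0\cap L_n$ is finitely generated, and $G_n$ is the HNN extension of $K_n$ along $\psi^n:E_0\to E_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Feighn and Handel \cite[Theorem 1.2 and its proof]{FH}, $K$ has a finitely generated subgroup $A*B$ containing $\psi(A)$ such that
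\[
G=\langle A*B,\ t\mid tat^{-1}=\psi(a),\ a\in A\rangle.
\]
Put $A_j=\psi^j(A)$ and $B_j=\psi^j(B)$. Then $K$ is the amalgam of the line of groups $A_j*B_j$, the $j$-th being glued to the next along $A_{j+1}$. Let $L_j$ be generated by the $A_i*B_i$ with $i<j$, and let $Q_j=B_j*B_{j+1}*\cdots$. We have $A_j\subseteq L_j$, $L_{j+1}=L_j*B_j$ and $K=L_j*Q_j$.

Let $E_j$ be the smallest free factor of $K$ containing $A_j$. It exists and is finitely generated, because $A_j$ lies in a finitely generated free factor and the intersection of two free factors is a free factor. Write $L_0=P_0*E_0$ and $P_j=\psi^j(P_0)$. The free factor $R_j$ contains $A_{j+1}$, hence $E_{j+1}$, hence $R_{j+1}$. This proves (1).

We have $K_n=E_0*B_0*\dots*B_{n-1}$, and this group contains $E_n=R_n\cap L_n$. The amalgam of the groups $\psi^{in}(K_n)$, $-k\le i<k$, along the intermediate $E_{in}$ is $E_{-kn}*B_{-kn}*\dots*B_{kn-1}$. These amalgams embed in $K$ and exhaust it, which proves (2).
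\end{proof}

\begin{lemma}\label{lem:periodic}
There are an integer $m\ge1$ and a $\psi$-invariant free factor system $\cC$ of $K$, possibly empty, with infinite cyclic members, such that $E_j\wedge R_{j+m}=\cC$ for all $j\in\ZZ$.
\end{lemma}
\begin{proof}
Regard $E_0\wedge R_k$ as a free factor system of $K$. These systems decrease with $k$, so they equal some $\cC$ for all $k\ge m$, with $m\ge1$.

A subgroup conjugate into both $L_1$ and $R_1$ is conjugate into $E_1$. Indeed, in a basis adapted to $P_1*E_1*Q_1$, its core graph has all its labels in $E_1$. So each member of $\cC=E_0\wedge R_{m+1}$ is conjugate into $E_1$, and $\cC\preceq E_1\wedge R_{m+1}=\psi\cC$. The two systems have the same complexity, so $\psi\cC=\cC$. Applying $\psi^j$ gives the stated equality.

If $M$ is a member of $\cC$, then $\psi^k(M)=xMx^{-1}$ for some $k\ge1$ and $x\in K$. Thus $\langle M,x^{-1}t^k\rangle\cong M\rtimes\ZZ$, and our hypothesis forces $\rk M=1$.
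\end{proof}

\subsection{An amalgam of finite index.}

\begin{proposition}\label{prop:structure}
For some $n\ge1$ we have $G_n=F*_HP$, where $F$ is free of finite rank, $H$ is strictly compressed in $F$, and $P$ is a free product of copies of $\ZZ$, $\ZZ^2$ and the Klein bottle group.
\end{proposition}
\begin{proof}
If $E_0=1$ then $G$ is free, and we take $F=H=1$. Otherwise put $\rho=2\rk E_0$, $n=2\rho m$ and $F=K_n$. Ascending chains of subgroups of bounded rank in a free group are stationary \cite{Tak}. So there is a maximal element $H$ among the subgroups of $F$ which contain $E_0$ and $E_n$ and have rank at most $\rho$. Every larger subgroup of $F$ has rank greater than $\rho$, so $H$ is strictly compressed.

Let $P$ be the HNN extension of $H$ along $\psi^n:E_0\to E_n$. Lemma \ref{lem:line} gives $G_n=F*_HP$. It remains to identify $P$.

The systems $H\wedge R_j$ decrease with $j$, and their complexities lie between $0$ and $2\rho-1$. So $H\wedge R_j=H\wedge R_{j+m}$ for some $j$ with $0\le j\le n-m$. Each member of $H\wedge E_j$ is then conjugate into both $E_j$ and $R_{j+m}$, hence into a member of $\cC$. Conversely, the members of $\cC$ are conjugate into every $E_i$. With $\cD=H\wedge\cC$, we obtain
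\begin{equation}\label{eq:nested}
H\wedge E_j=\cD,\qquad\cD\preceq H\wedge E_0\preceq H\wedge L_j,\qquad\cD\preceq H\wedge E_n\preceq H\wedge R_j.
\end{equation}
The members of $\cD$ are infinite cyclic.

Let $Y$ be the core graph of $H$ in a basis adapted to $K=P_j*E_j*Q_j$. Let $Y_L$, $Y_R$ and $Y_E$ consist of all the vertices of $Y$ and of the edges labelled in $L_j$, $R_j$ and $E_j$, respectively. Their non-contractible components represent $H\wedge L_j$, $H\wedge R_j$ and $\cD$. Since $Y=Y_L\cup Y_R$ and $Y_E=Y_L\cap Y_R$, the graph $Y$ is homotopy equivalent to the double mapping cylinder of $Y_L\leftarrow Y_E\to Y_R$. Up to homotopy, this is $Y_L\sqcup Y_R$ together with some arcs and one annulus for each member of $\cD$.

By \eqref{eq:nested} we may replace $Y_L$ by a homotopy equivalent graph made of disjoint roses, one for each member of $H\wedge E_0$, and of further points and arcs, in such a way that the annuli are attached along distinct petals. We treat $Y_R$ likewise, using $H\wedge E_n$. Call a petal \emph{marked} if an annulus is attached to it.

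As $E_0,E_n\subseteq H$, one rose on the left represents $E_0$ and one rose on the right represents $E_n$. Their marked petals represent $E_0\wedge\cC$ and $E_n\wedge\cC$. We get a space with fundamental group $P$ by joining these two roses with the mapping cylinder of a homotopy equivalence which induces $\psi^n$. Since $\cC$ is invariant, this equivalence matches the marked petals bijectively, up to free homotopy and orientation.

Collapse the mapping cylinder onto its target. Up to homotopy, we are left with points, arcs, roses and annuli. Each end of an annulus is attached homeomorphically to a petal, and each petal receives at most two ends. Finally, separate the petals of each rose by inserting arcs. The space now consists of disjoint points, circles, annuli, tori and Klein bottles, joined by arcs. Its fundamental group has the stated form.
\end{proof}

\subsection{Comparison with previous results.}\label{ss:comp}

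The permanence result in \cite{Popa} concerns amalgams over finite groups, and rests on the fact that two splittings over a finite group are conjugate. It fails in general over infinite amenable groups \cite[Remarks 1.6]{Popa}. In Corollary \ref{cor:amalgam} the amalgamated subgroup may be non-amenable, and nothing is asked of its position in $P$.

On the embedding side, Shlyakhtenko \cite{Shl26} recently proved that the factors of closed hyperbolic surface groups are free group factors. He deduced that the factor of every finitely generated non-elementary Fuchsian group embeds in an interpolated free group factor. His proof constructs a free complement to the commutator in $L(\FF_2)$, using automorphisms which preserve that particular word. For surface groups his conclusion about $L(\Gamma)$ is stronger than ours, but it does not concern cocycle actions on arbitrary factors. The idea of deforming group elements by noise built from $\ell^2$-cocycles is known from free probability \cite{Shl09}. In Section \ref{sec:3} the noise is taken inside $N$ itself, which may be hyperfinite, and its area is what steers the words $h_j$.

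Some restriction on the subgroups $\FF_k\rtimes\ZZ$ is necessary, since no group in $\VC$ contains $\FF_2\times\ZZ$ \cite[Theorem 0.2]{Popa}. Among the finitely generated virtually free-by-cyclic groups, we leave undecided those which contain some $\FF_k\rtimes\ZZ$ with $2\le k<\infty$ but no $\FF_2\times\ZZ$. The figure-eight knot group is one of them.

\subsection{The main Theorem and its consequences.}

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a finitely generated virtually free-by-cyclic group with no subgroup $\FF_k\rtimes\ZZ$, $2\le k<\infty$. Then $\Gamma\in\VC$. That is, the $2$-cocycle of every free cocycle action of $\Gamma$ on every II$_1$ factor is a coboundary.
\end{theorem}
\begin{proof}
By Proposition \ref{prop:structure}, $\Gamma$ has a subgroup $F*_HP$ of finite index, with $H$ strictly compressed in $F$ and $P$ a free product of amenable groups. Apply Theorem \ref{thm:popa}, Corollary \ref{cor:amalgam} and Lemma \ref{lem:index}.
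\end{proof}

The \emph{primitivity rank} $\pi(w)$ of an element $w\neq1$ of a free group is the least rank of a subgroup which contains $w$ as a non-primitive element, or $\infty$ if there is none. The one-relator group defined by $w$ has torsion exactly when $\pi(w)=1$. The case $\pi(w)\ge3$ is that of negative immersions \cite{LW}. A generic word in $d$ generators has $\pi(w)=d$ \cite{Puder}.

\begin{corollary}\label{cor:examples}
The following groups belong to $\VC$:
\begin{enumerate}
\item every finitely generated one-relator group $\langle S\mid w\rangle$ with $\pi(w)\ne2$;
\item every finitely generated discrete subgroup of $\mathrm{PSL}_2(\CC)$ of infinite covolume;
\item every hyperbolic group which acts properly and cocompactly on a CAT(0) cube complex, and whose boundary has Ahlfors regular conformal dimension less than $2$.
\end{enumerate}
\end{corollary}
\begin{proof}
By Theorem \ref{thm:popa} and Lemma \ref{lem:index}, we may assume that the group $\Gamma$ is neither amenable nor virtually free. We check the hypotheses of Theorem \ref{thm:main}.

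(1) These groups are virtually free-by-cyclic \cite{KL}, and they are hyperbolic and locally quasiconvex \cite{Linton}. An infinite quasiconvex subgroup of a hyperbolic group has finite index in its normalizer. This excludes $\FF_k\rtimes\ZZ$.

(2) By Selberg's lemma we may assume that $\Gamma$ is torsion-free. It is then the fundamental group of an open aspherical $3$-manifold. Finitely generated $3$-manifold groups of rational cohomological dimension less than $3$ are virtually free-by-cyclic \cite{KL3}. A subgroup $\FF_k\rtimes\ZZ$, $k\ge2$, would be a non-elementary Kleinian group of Euler characteristic zero. The boundary of a compact core of its quotient manifold would consist of tori. So it would have finite covolume, and so would $\Gamma$.

(3) The group is virtually compact special \cite{Agol}. Its boundary has topological dimension at most $1$, so its rational cohomological dimension is at most $2$ \cite{BM}. Bourdon \cite{Bourdon} proved that, for $p>1$ larger than the conformal dimension, $H^2(\Gamma,\ell^p\Gamma)=0$ and $\Gamma$ has a proper $1$-cocycle with values in a sum of copies of $\ell^p\Gamma$. Take $p=2$.

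The first fact gives $b_2^{(2)}(\Gamma)=0$. A hyperbolic virtually compact special group of rational cohomological dimension $2$ with $b_2^{(2)}=0$ is virtually free-by-cyclic \cite{KL}. The second fact gives $b_1^{(2)}>0$ for every finitely generated non-amenable subgroup, whereas $b_1^{(2)}(\FF_k\rtimes\ZZ)=0$ \cite{Luck}.
\end{proof}

The last corollary holds for any group in $\VC$, as observed in \cite{Popa}.

\begin{corollary}
Let $\Gamma$ be as in Theorem \ref{thm:main} or Corollary \ref{cor:examples}.
\begin{enumerate}
\item For every II$_1$ factor $N$, an injective homomorphism $\Gamma\to\Out(N)$ lifts to $\Aut(N)$ if and only if its obstruction in $H^3(\Gamma,\mathbb T)$ vanishes.
\item There is a trace-preserving embedding $L(\Gamma)\subseteq L(\FF_2)$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) The obstruction vanishes exactly when the homomorphism comes from a generalized crossed product \cite[1.1]{Popa}. This is the case if there is a lift. Conversely, such a product is free, so it has a splitting $U$, and $g\mapsto\mathrm{Ad}(U_g)$ is a lift.

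(2) We use the construction of \cite{CJ}. Write $\Gamma=\FF_d/R$ with $2\le d<\infty$ and $R\ne1$. Every nontrivial element of $\FF_d$ has infinitely many $R$-conjugates. So the cosets of $R$ define a free generalized crossed product of $L(R)$ with $\Gamma$ inside $L(\FF_d)$. A splitting $U$ has $\tau(U_g)=0$ for $g\ne1$. It therefore generates a copy of $L(\Gamma)$ in $L(\FF_d)\subseteq L(\FF_2)$.
\end{proof}

\end{document}
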